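\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremn}{Theorem}[section]
\newtheorem{lemman}[theoremn]{Lemma}
\newtheorem{propositionn}[theoremn]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theoremn]{Definition}
\newtheorem{example}[theoremn]{Example}

\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\baselineskip 13pt

\title[Almost all $p$-groups are strongly resistant]{Almost all $p$-groups are strongly resistant \\ and \\ force $p$-nilpotency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all groups of order $p^n$ carry no saturated fusion system other than the inner one. More precisely, for every prime $p$ and every $n$ exceeding an absolute constant, the following holds for all groups $P$ of order $p^n$ apart from a proportion of at most $p^{-n^2/10}$: whenever $P$ is strongly closed in a saturated fusion system $\F$ on a $p$-group $S$, all $\F$-morphisms between subgroups of $P$ are induced by $S$, and $P\unlhd \F$. The bound is best possible up to the constant $1/10$. Hence, when $p$-groups are counted by their order, almost all of them are strongly resistant, force $p$-nilpotency, and have a $p$-group as automorphism group. Statements of this kind were known when the groups are counted by the number of generators and the lower $p$-length. The proof combines K{\i}zmaz's fusion theorem for strongly closed subgroups with transfer and with a count of central extensions.
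\end{abstract}
\maketitle

\section{Introduction}

The isomorphism type of a Sylow $p$-subgroup restricts the fusion that a finite group can induce on it. For some $p$-groups $P$, the normalizer of $P$ controls fusion in every group having $P$ as a Sylow $p$-subgroup. These are the Swan groups of Martino and Priddy \cite{MP}, and their analogues for saturated fusion systems are the resistant groups of \cite{Stan} and \cite{Drv}. For some $P$ even more is true: every such group has a normal $p$-complement. Computer searches \cite{Aov,PS,Ten} suggest that the $p$-groups which carry rich fusion are rare. For instance, only $8$ of the $9310$ groups of order $3^7$ support a saturated fusion system $\F$ with $O_3(\F)=1$ and $O^3(\F)=\F$ \cite{PS}.

There are classical theorems in this direction. Martin \cite{Mar} showed that the automorphism group of almost every $p$-group is a $p$-group (see also Helleloid and Martin \cite{HM}). Building on this, Henn and Priddy \cite{HP} showed that almost every $p$-group forces $p$-nilpotency (see also Th\'evenaz \cite{Thv}). In these theorems, ``almost every'' refers to groups with a prescribed number of generators and a prescribed bound on the lower $p$-length. To the best of our knowledge, the corresponding problem for groups of a given order has remained open, even for automorphism groups, where it is a question of Mann \cite{Man}.

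There are two difficulties. First, the bounds of Higman \cite{Hig}, Sims \cite{Sim}, and Newman and Seeley (see \cite{Bnv}) determine the number of groups of order $p^n$ only up to a factor $p^{O(n^{5/2})}$. The exceptions form a proportion of at least $p^{-3n^2/2}$ (Example \ref{ex sharp}), so these bounds cannot separate them from the rest. Secondly, the criterion behind the theorem of Henn and Priddy, namely that all elements of order $p$ are central, holds for almost no group of order $p^n$ when $p$ is odd (Example \ref{ex central}).

In this paper we solve the problem. We work in the setting of K{\i}zmaz \cite{Kiz}, in which $P$ is only assumed to be strongly closed. His idea is that the fusion inside such a subgroup is generated by automorphisms of subgroups of $P$ itself, so it can be studied without any knowledge of the over group. All groups in this paper are finite, and they are counted up to isomorphism. \newline

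\textbf{Definitions}
\begin{enumerate}
\item[(\textbf{a})] Following \cite{Kiz}, a $p$-group $P$ is \textbf{strongly resistant} if $P\unlhd\F$ for every saturated fusion system $\F$, on any $p$-group $S\geq P$, in which $P$ is strongly closed. If this is required only for $S=P$, then $P$ is \textbf{resistant}.
\item[(\textbf{b})] A group $P$ of order $p^n$ is called \textbf{rigid} if the following holds. Whenever $R\leq P$ satisfies $|P:R\Phi(P)|\leq pn$ and $\phi:R\to P$ is an injective homomorphism, we have $x\phi\in x\Phi(P)$ for all $x\in R$.
\end{enumerate}

Rigidity concerns only subgroups which cover nearly all of $P/\Phi(P)$. Our first theorem shows that it nevertheless determines the fusion of all subgroups of $P$.

\begin{theorem}\label{thm A}
Let $\F$ be a saturated fusion system on a $p$-group $S$, and let $P$ be a rigid, strongly $\F$-closed subgroup of $S$. Then $Hom_{\F}(Q,P)=Hom_S(Q,P)$ for all $Q\leq P$, and $P\unlhd \F$.
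\end{theorem}

The second theorem is the main counting result.

\begin{theorem}\label{thm B}
There is an absolute constant $n_0$ such that, for every prime $p$ and every $n\geq n_0$, the proportion of groups of order $p^n$ which are not rigid is at most $p^{-n^2/10}$.
\end{theorem}

The proof does not require an asymptotic formula for the number of groups. We first show that most groups of order $p^n$ have a central elementary abelian subgroup of rank about $n/3$ which fills up most of the Frattini subgroup. We then compare rigid and nonrigid groups separately for each possible quotient by this subgroup.

\begin{corollary}\label{cor C}
Let $p$ be a prime and $n\geq n_0$. Apart from a proportion of at most $p^{-n^2/10}$, every group $P$ of order $p^n$ has all of the following properties:
\begin{enumerate}
\item[(a)] $P$ is strongly resistant.
\item[(b)] $\F_P(P)$ is the only saturated fusion system on $P$.
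\item[(c)] Every group with Sylow $p$-subgroup $P$ is $p$-nilpotent.
\item[(d)] Every block with defect group $P$ over an algebraically closed field $k$ of characteristic $p$ is nilpotent, and so is Morita equivalent to $kP$.
\item[(e)] $Aut(P)$ is a $p$-group.
\end{enumerate}
\end{corollary}

As $n_0$ does not depend on $p$, the proportion of exceptions tends to $0$ both when $n\to\infty$ and when $p\to\infty$ with $n\geq n_0$ fixed. We have not tried to compute $n_0$.

The proof of Theorem \ref{thm A} adapts the transfer arguments of Yoshida \cite{Yos} and Tate \cite{Tat}, which were extended to fusion systems by D\'iaz, Glesser, Park and Stancu \cite{Dgps}. The idea of counting groups as orbits, and of showing that most stabilizers are small, goes back to \cite{Hig}, \cite{Mar} and \cite{HM}.

\textbf{The organization of the paper:} Section 2 collects the results that we quote. In Section 3 we set up transfer for a strongly closed subgroup, prove Theorem \ref{thm A} and give some examples. Section 4 contains the enumeration, and ends with the proofs of Theorem \ref{thm B} and Corollary \ref{cor C}.

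\section{Preliminaries}

\subsection{Some basics related to fusion systems}

We refer to \cite{Ako} for the standard terminology. Morphisms and linear maps are written on the right, except that homomorphisms to $\Fp$, cocycles and forms are written on the left. Let $\F$ be a saturated fusion system on $S$.

\begin{enumerate}
\item[$\bullet$] $P\leq S$ is \textbf{strongly $\F$-closed} if no element of $P$ is $\F$-conjugate to an element of $S\setminus P$.
\item[$\bullet$] If $P$ is strongly $\F$-closed, a homomorphism $\lambda:P\to\Fp$ is \textbf{$\F$-stable} if $\lambda(x\phi)=\lambda(x)$ whenever $x\in Q\leq P$ and $\phi\in Hom_{\F}(Q,P)$.
\item[$\bullet$] If $Q$ is fully $\F$-normalized, then $Aut_S(Q)\in Syl_p(Aut_{\F}(Q))$.
\end{enumerate}

K{\i}zmaz attaches to a strongly $\F$-closed subgroup $P$ its \textbf{$\F$-essential subgroups with respect to $P$}. We need only two of their properties: such a subgroup $Q$ is a fully $\F$-normalized subgroup of $P$, and $Aut_{\F}(Q)$ is not a $p$-group.

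\begin{theoremn}\cite[Theorems A and B]{Kiz}\label{thm Kiz}
Let $P$ be strongly $\F$-closed.
\begin{enumerate}
\item[(a)] Every $\F$-isomorphism between subgroups of $P$ is a composite of restrictions of elements of groups $Aut_{\F}(Q)$, where $Q=P$ or $Q$ is $\F$-essential with respect to $P$.
\item[(b)] If no subgroup is $\F$-essential with respect to $P$, then $P\unlhd\F$.
\end{enumerate}
\end{theoremn}

The next result provides the characteristic biset proposed by Linckelmann and Webb.

\begin{theoremn}\cite[Proposition 5.5]{Blo}\label{thm biset}
There is a finite $(S,S)$-biset $\mathcal B$, free as a right $S$-set, with the following properties.
\begin{enumerate}
\item[(a)] For $b\in\mathcal B$ and $Q\leq S$, put $Q_b=\{x\in Q\mid xb\in bS\}$ and define $\phi_b$ by $xb=b(x\phi_b)$. Then $\phi_b\in Hom_{\F}(Q_b,S)$.
\item[(b)] For every $\phi\in Hom_{\F}(Q,S)$ there is a bijection $\sigma$ of $\mathcal B$ with $\sigma(xbs)=(x\phi)\sigma(b)s$ for all $x\in Q$, $b\in \mathcal B$ and $s\in S$.
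\item[(c)] $|\mathcal B|/|S|\equiv 1 \pmod p$.
\end{enumerate}
\end{theoremn}

\subsection{Some facts on $p$-groups}

We write $d(P)$ for the rank of $P/\Phi(P)$. The lower $p$-central series of $P$ is given by $\Pi_1=P$ and $\Pi_{i+1}=[\Pi_i,P]\Pi_i^p$, so that $\Pi_2=\Phi(P)$. The following facts are standard.

\begin{lemman}\label{lem series}
Let $a_1,\ldots,a_r$ generate $P$.
\begin{enumerate}
\item[(a)] If the elements $b_j$ span $\Pi_i/\Pi_{i+1}$, then the elements $[b_j,a_k]$ and $b_j^p$ span $\Pi_{i+1}/\Pi_{i+2}$.
\item[(b)] An automorphism of $P$ which is trivial on $P/\Phi(P)$ is trivial on every $\Pi_i/\Pi_{i+1}$, and has $p$-power order.
\end{enumerate}
\end{lemman}

\begin{lemman}\label{lem quoted}
The following hold:
\begin{enumerate}
\item[(a)] (Higman \cite{Hig}) There are at least $p^{2n^2(n-6)/27}$ groups of order $p^n$.
\item[(b)] (Green \cite{Gre}) If $|X|=p^N$, then the Schur multiplier $M(X)$ has order at most $p^{N(N-1)/2}$.
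\end{enumerate}
\end{lemman}

For $R\leq P$, let $\tr_R^P:Hom(R,\Fp)\to Hom(P,\Fp)$ be the corestriction. It is transitive, it satisfies the Mackey formula, and $\tr_R^P(\lambda|_R)=|P:R|\lambda$ for $\lambda\in Hom(P,\Fp)$.

\section{Main Results}

In the first subsection we produce $\F$-stable homomorphisms on a strongly closed subgroup. In the second we apply this to the terms of the lower $p$-central series of $P$, and use Theorem \ref{thm Kiz} to pass from each term to the next. The last subsection contains examples.

\subsection{Transfer in a strongly closed subgroup}

The first lemma explains the number $pn$ in the definition of rigidity.

\begin{lemman}\label{lem vanishing}
Let $|P|=p^n$, $R\leq P$ and $\theta\in Hom(R,\Fp)$. If $\tr_R^P\theta\neq 0$, then $|P:R\Phi(P)|\leq pn$.
\end{lemman}

\begin{proof}[\textbf{Proof.}]
Choose $x\in P$ on which $\tr_R^P\theta$ is nonzero. Set $M=\langle R,\Phi(P),x\rangle$ and $\theta_1=\tr_R^M\theta$. Then $M\unlhd P$ and $|M:R\Phi(P)|\leq p$. The restriction of $\tr_M^P\theta_1$ to $M$ is nonzero, and it equals $\sum_{g\in P/M}\theta_1^g$.

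Thus the annihilator of $\theta_1$ in $\Fp[P/M]$ does not contain the sum of the group elements. This sum lies in every nonzero ideal of $\Fp[P/M]$, so the annihilator is zero. Hence $|P:M|\leq\dim Hom(M,\Fp)\leq n$.
\end{proof}

\begin{lemman}\label{lem stable}
Let $\F$ be a saturated fusion system on $S$, let $K$ be strongly $\F$-closed, and let $\lambda:K\to\Fp$ be a homomorphism invariant under conjugation by $S$. For $b\in\mathcal B$, define $\delta_b\in Hom(K_b,\Fp)$ by $\delta_b(x)=\lambda(x\phi_b)-\lambda(x)$. If
$$\sum_{b\in K\backslash\mathcal B/S}\tr_{K_b}^K\delta_b=0,$$
then $\lambda$ is $\F$-stable.
\end{lemman}

\begin{proof}[\textbf{Proof.}]
Put $\lambda_b(x)=\lambda(x\phi_b)$ for $x\in K_b$, which is defined since $K$ is strongly closed. For $Q\leq K$, set
$$T_Q=\sum_{b\in Q\backslash \mathcal B/S}\tr_{Q_b}^Q\lambda_b .$$
For $y\in K$ and $s\in S$ we have $K_{ybs}=yK_by^{-1}$ and $\lambda_{ybs}(x)=\lambda_b(x^y)$. So $T_Q$ does not depend on the representatives, and the Mackey formula gives $T_K|_Q=T_Q$.

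Let $\phi\in Hom_{\F}(Q,K)$, and let $\sigma$ be as in Theorem \ref{thm biset}(b). Then $(Q\phi)_{\sigma(b)}=Q_b\phi$ and $\lambda_{\sigma(b)}(x\phi)=\lambda_b(x)$ for $x\in Q_b$. Hence $T_{Q\phi}(x\phi)=T_Q(x)$ for $x\in Q$, that is, $T_K$ is $\F$-stable. Finally,
$$T_K=\sum_{b\in K\backslash\mathcal B/S}\big(|K:K_b|\lambda+\tr_{K_b}^K\delta_b\big)=\frac{|\mathcal B|}{|S|}\lambda=\lambda. \qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm A}}

\begin{proof}[\textbf{Proof of Theorem A}]
We may assume that $P\neq 1$. By rigidity, $S$ acts trivially on $P/\Phi(P)$, and so on each $\Pi_i/\Pi_{i+1}$. We prove the following statement for all $i\geq 2$:

\medskip
\noindent $(*)_i$ \quad \textit{for every $Q\leq P$ and $\phi\in Hom_{\F}(Q,P)$, there is $s\in S$ with $x\phi\in x^s\Pi_i$ for all $x\in Q$.}
\medskip

Let $\lambda\in Hom(P,\Fp)$, and take $K=P$ in Lemma \ref{lem stable}. If $|P:P_b\Phi(P)|\leq pn$, then $\delta_b=0$ by rigidity. Otherwise $\tr_{P_b}^P\delta_b=0$ by Lemma \ref{lem vanishing}. So every $\lambda$ is $\F$-stable, which gives $(*)_2$ with $s=1$.

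Now assume $(*)_i$ for some $i\geq 2$. Then $\Pi_1,\ldots,\Pi_i$ are strongly $\F$-closed. Put $K=\Pi_i$, and let $\lambda:K\to\Fp$ be a homomorphism vanishing on $\Pi_{i+1}$. It is $S$-invariant. For each representative $b$ of $P\backslash\mathcal B/S$, choose $s_b\in S$ for $\phi_b:P_b\to P$ as in $(*)_i$, and define
$$\theta_b(x)=\lambda\big((x^{s_b})^{-1}(x\phi_b)\big)\qquad\text{for } x\in P_b.$$
As $K/\Pi_{i+1}$ is central in $P/\Pi_{i+1}$, the map $\theta_b$ is a homomorphism. For $y\in P$ and $x\in K_{yb}=K\cap yP_by^{-1}$, we have $\theta_b(x^y)=\delta_{yb}(x)$. The Mackey formula therefore gives
$$\sum_{b\in K\backslash\mathcal B/S}\tr_{K_b}^K\delta_b=\Big(\sum_{b\in P\backslash\mathcal B/S}\tr_{P_b}^P\theta_b\Big)\Big|_K .$$
The right hand side is zero since $K\leq\Phi(P)$. So $\lambda$ is $\F$-stable by Lemma \ref{lem stable}.

Together with $(*)_i$, this shows that $x\phi\in x\Pi_{j+1}$ whenever $j\leq i$, $x\in\Pi_j$ and $\phi$ is an $\F$-morphism defined on $x$. Let $Q$ be equal to $P$ or $\F$-essential with respect to $P$. Then $Aut_{\F}(Q)$ normalizes the subgroups $Q\cap\Pi_j$ for $j\leq i+1$, and acts trivially on the successive factors. Hence it induces a $p$-group on $Q/(Q\cap\Pi_{i+1})$. Since $Aut_S(Q)$ is a Sylow $p$-subgroup of $Aut_{\F}(Q)$, it induces the same group. Thus $(*)_{i+1}$ holds for the elements of $Aut_{\F}(Q)$. The condition passes to restrictions and composites as $\Pi_{i+1}\unlhd S$, and so $(*)_{i+1}$ follows from Theorem \ref{thm Kiz}(a).

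Taking $i$ with $\Pi_i=1$, we obtain the first claim. In particular, $Aut_{\F}(Q)$ is a $p$-group for all $Q\leq P$. So no subgroup is $\F$-essential with respect to $P$, and $P\unlhd\F$ by Theorem \ref{thm Kiz}(b).
\end{proof}

\subsection{Examples}

The first example shows that proper subgroups are needed in the definition of rigidity.

\begin{example}
Let $P$ be semidihedral of order $16$. Its three maximal subgroups are pairwise nonisomorphic, so $Aut(P)$ acts trivially on $P/\Phi(P)$. However, $P$ is a Sylow $2$-subgroup of the simple group $M_{11}$, and so it is not resistant.
\end{example}

Next we see that the exponent in Theorem \ref{thm B} has the correct order of magnitude.

\begin{example}\label{ex sharp}
Let $h(n)$ be the number of groups of order $p^n$. Such a group is a central extension of a group of order $p^{n-1}$, which has a power-commutator presentation with $n(n-1)/2$ relations. So $h(n)\leq p^{n^2/2}h(n-1)$. Let $E$ be a Sylow $p$-subgroup of $SL_3(p)$ and let $|H|=p^{n-3}$. The group $SL_3(p)\times H$ shows that $E\times H$ is not resistant. By the Krull--Schmidt theorem, we obtain $h(n-3)\geq p^{-3n^2/2}h(n)$ nonresistant groups of order $p^n$.
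\end{example}

For $p$ odd, a group with $\Omega_1(P)\leq Z(P)$ is strongly resistant by \cite[Corollary E]{Kiz}. The last example, which uses the results of Section 4, shows that this criterion rarely applies.

\begin{example}\label{ex central}
Let $p$ be odd, and let $P$ be rigid and $\frac1{10}$-typical in the sense of Definition \ref{def typical}. Almost all groups of order $p^n$ are of this kind. As $P$ has no direct factor of order $p$, we have $\Omega_1(Z(P))\leq\Phi(P)$. So $d(Z(P))\leq 13n/30<14n/30\leq d(P)$. On the other hand, $\Omega_1(P)\leq Z(P)$ would imply $d(P)\leq d(Z(P))$ by a theorem of Thompson \cite[III.12.2]{Hup}.
\end{example}

\section{Applications}

In this section we show that Theorem \ref{thm A} applies to almost all $p$-groups. Logarithms are to the base $p$, and the constants implied by the $O$-notation are absolute. For a group $P$ of order $p^n$, we set
$$Z^{\circ}(P)=\Omega_1(Z(P)\cap\Phi(P)),\qquad r=d(P),\qquad z=\log|Z^{\circ}(P)|,\qquad m=n-r-z.$$

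\begin{definition}\label{def typical}
We say that $P$ is \textbf{$\epsilon$-typical} if $|z-n/3|\leq\epsilon n$ and $m\leq \epsilon n$.
\end{definition}

\subsection{The shape of a typical $p$-group}

\begin{theoremn}\label{thm typical}
For every $\epsilon>0$ there are $\eta>0$ and $n_1$ such that, for all $p$ and all $n\geq n_1$, at most $p^{(2/27-\eta)n^3}$ groups of order $p^n$ are not $\epsilon$-typical.
\end{theoremn}

We need a suitable presentation for each group $P$ of order $p^n$. Put $\Phi=\Phi(P)$, $Z_0=Z(P)\cap\Phi$ and $z_0=\log|Z_0|$.

There is a subset $H$ of $P$ with $|H|\leq\sqrt n$ such that $C=C_{\Phi}(H)$ satisfies
\begin{equation}\label{eq almost central}
|C:C_C(x)|\leq p^{\sqrt n}\qquad\text{for all } x\in P.
\end{equation}
Indeed, start with the empty set, and add an element violating (\ref{eq almost central}) as long as there is one. Each step divides $|C|$ by more than $p^{\sqrt n}$. Set $c=\log|C|$, and note that $Z_0\leq C$.

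Choose a chief series $P=P_1>\cdots>P_{n+1}=1$ through $\Phi=P_{r+1}$ and $Z_0=P_{n-z_0+1}$, and put $c_j=\log|C_C(P_{j+1})|$. Every subgroup containing $\Phi$ is normal in $P$. So we can choose $P_r,P_{r-1},\ldots$ in turn in such a way that $P_j$ does not centralize $C_C(P_{j+1})$ unless this group is $Z_0$. Then
\begin{equation}\label{eq greedy}
c_j\leq c \ \text{ for all } j,\qquad c_j\leq\max\{z_0,\,c-(r-j)\}\ \text{ for } j\leq r.
\end{equation}

Let $J$ be the set of indices $j$ with $C\cap P_j\nleq P_{j+1}$. Then $|J|=c$, and all elements of $J$ exceed $r$. Choose $g_j\in P_j\setminus P_{j+1}$, with $g_j\in C$ for $j\in J$. Each element of $P$ has a unique \textbf{normal form} $g_1^{e_1}\cdots g_n^{e_n}$ with $0\leq e_j<p$.

For each $i$, let $J_i$ be the set of $j\in J$ with $C_C(g_i)\cap P_j\leq P_{j+1}$. Then $|J_i|\leq\sqrt n$ by (\ref{eq almost central}). If $j\in J\setminus J_i$, then $C_C(g_i)$ contains an element with a normal form
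$$w_{ij}=g_j\prod_{k\in J_i,\ k>j}g_k^{e_k}.$$
To see this, start with an element of $C_C(g_i)\cap g_jP_{j+1}$. Its normal form involves only indices in $J$. For the indices $k\in J\setminus J_i$ with $k>j$, taken in increasing order, remove $g_k$ by multiplying on the right by an element of $C_C(g_i)\cap P_k$.

Finally, Lemma \ref{lem series}(a) gives elements $a_1,\ldots,a_n$, forming bases of the successive factors $\Pi_i/\Pi_{i+1}$, such that $a_j=g_j$ for $j\leq r$ and each later $a_j$ is a commutator or a $p$-th power of earlier terms.

We fix all these choices for each $P$. The \textbf{record} of $P$ consists of the following:
\begin{enumerate}
\item[$\bullet$] the numbers $r$, $z_0$, $|H|$, $c_j$, and the sets $J$ and $J_i$;
\item[$\bullet$] the normal forms of all $g_i^p$, of all $g_i^h$ with $h\in H$, and of all $w_{ij}$;
\item[$\bullet$] the normal forms of $g_j^{g_i}$ and $g_i^{g_j}$ for all $i$ and all $j\in J_i$;
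\item[$\bullet$] the definitions of the $a_j$, and the expression of each $g_i$ in the form $a_1^{e_1}\cdots a_n^{e_n}$.
\end{enumerate}
Since $|H|\leq \sqrt n$ and $|J_i|\leq\sqrt n$, there are $p^{O(n^{5/2})}$ possible records.

\begin{lemman}\label{lem count}
Fix a record and an integer $k$ with $0\leq k\leq n-z_0$. The number of groups having this record is at most $p^N$, where
$$N=rk\Big(z_0+\frac k2\Big)+\sum_{\substack{i<j\leq n-z_0-k\\ i,j\notin J}}c_j .$$
\end{lemman}

\begin{proof}[\textbf{Proof.}]
We say that $P_j$ is \textit{known} if the multiplication of its normal forms is determined. If $P_{j+1}$ and the automorphism induced on it by $g_j$ are known, then $P_j$ is known, because $g_j^p$ is recorded. Put $l=n-z_0-k+1$.

First choose the normal forms of $g_j^{g_i}$ for $i\leq r$ and $j\geq l$. Each lies in $g_jP_{j+1}$, and equals $g_j$ if $j>n-z_0$. So there are at most $p^{rk(z_0+k/2)}$ choices. If $j\geq l$ and $P_j$ is known, then the automorphisms of $P_j$ induced by $g_1,\ldots,g_r$ are known. By the last item of the record, so are those induced by all $g_i$. By downward induction on $j$, the group $P_l$ and the action of every $g_i$ on it are known.

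Now we determine $y=g_j^{g_i}$ for $i<j<l$. We take $i$ in decreasing order and, for fixed $i$, we take $j$ in decreasing order. Thus $P_{i+1}$ is known, and so is the automorphism $\alpha$ of $P_{j+1}$ induced by $g_i$. If $j\in J_i$ or $i\in J_j$, then $y$ is recorded. If $j\in J\setminus J_i$, write $w_{ij}=g_jv$; then $y=w_{ij}(v\alpha)^{-1}$. If $i\in J\setminus J_j$, write $w_{ji}=g_iv$ with $v\in P_{i+1}$; then $y=g_j^{v^{-1}}$. So there is no choice unless $i,j\notin J$.

Suppose that $i,j\notin J$. For $h\in H$, put $h'=h^{g_i}=h(g_i^{-1}g_i^h)^{-1}$. The element $g_i^{-1}g_i^h$ of $P_{i+1}$ and the action of $h$ on $P_{i+1}$ can be read from the record. So the action of $h'$ on $P_{i+1}$ is known. The element $y$ lies in $g_j(\Phi\cap P_{j+1})$ and satisfies
$$(x\alpha)^y=(x^{g_j})\alpha\quad\text{for } x\in P_{j+1},\qquad\qquad y^{-1}y^{h'}=(g_j^{-1}g_j^h)\alpha\quad\text{for } h\in H.$$
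Everything in these conditions other than $y$ is known. If $y_1$ is another solution, then $y_1y^{-1}$ lies in $\Phi$ and centralizes both $P_{j+1}$ and $H^{g_i}$. So $y_1y^{-1}\in C_C(P_{j+1})^{g_i}$, and there are at most $p^{c_j}$ choices for $y$.
\end{proof}

Taking $k=0$ gives $N\leq c(n-c)^2/2\leq 2n^3/27$, which recovers the upper bound of Sims, Newman and Seeley. We need to understand the cases in which this is nearly attained.

\begin{proof}[\textbf{Proof of Theorem \ref{thm typical}}]
Suppose that the theorem fails for some $\epsilon$. There are only polynomially many values of $(r,c,z_0,z)$. So there is a sequence of tuples $(p,n,r,c,z_0,z)$ with $n\to\infty$, each of which belongs to at least $p^{(2/27-o(1))n^3}$ groups that are not $\epsilon$-typical. We may assume that $(r,c,z_0,z)/n$ converges to $(\rho,\gamma,\zeta_0,\zeta)$. It is enough to show that $\rho=2/3$ and $\zeta=1/3$.

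Lemma \ref{lem count} with $k=n-z_0$ gives $N\leq rn^2/2$, and so $\rho>0$. Next take $k=0$, and use the second inequality of (\ref{eq greedy}) for the pairs $i<j\leq r/2$. We get
$$\frac2{27}\leq\frac{\gamma(1-\gamma)^2}{2}-\frac{\rho^2}{8}\min\Big\{\gamma-\zeta_0,\frac\rho2\Big\}.$$
The first term on the right has its maximum $2/27$ only at $\gamma=1/3$. Thus $\gamma=\zeta_0=1/3$.

Put $\mu=2/3-\rho$, so that $\mu\geq0$, and choose $k$ such that $k/n$ tends to $\kappa=\mu/3$. Then
$$\frac2{27}\leq\rho\kappa\Big(\frac13+\frac\kappa2\Big)+\frac16\Big(\frac23-\kappa\Big)^2\leq\frac2{27}-\frac{\mu\kappa}3+\frac{\kappa^2}2=\frac2{27}-\frac{\mu^2}{18}.$$
Hence $\rho=2/3$.

It follows that $X=P/Z_0$ has Frattini subgroup of order $p^{o(n)}$. Counting power-commutator presentations, we see that there are $p^{o(n^3)}$ possibilities for $X$. There are at most $2^n$ possibilities for the abelian group $Z_0$, which has rank $z$. By the universal coefficient theorem and Lemma \ref{lem quoted}(b),
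$$|H^2(X,Z_0)|\leq p^{n^2}|M(X)|^z\leq p^{n^2+z(n-z_0)^2/2}.$$
So $2/27\leq 2\zeta/9$. As $\zeta\leq\zeta_0$, we obtain $\zeta=1/3$.
\end{proof}

\subsection{Random central extensions}

Throughout this subsection, $\epsilon>0$ is small, and $n$ is large in terms of $\epsilon$ alone. We fix integers with $r+z+m=n$, $|z-n/3|\leq\epsilon n$ and $0\leq m\leq\epsilon n$. We also fix a $p$-group $X$ with $d(X)=r$ and $|\Phi(X)|=p^m$.

\begin{theoremn}\label{thm fibre}
Among the groups $P$ of order $p^n$ with $P/Z^{\circ}(P)\cong X$, if there are any, the proportion of those which are not rigid is at most $p^{-(1/9-O(\epsilon))n^2}$.
\end{theoremn}

Let $Z$ be elementary abelian of rank $z$, put $V=X/\Phi(X)$, and denote images in $V$ by bars. For a normalized cocycle $f:X\times X\to Z$, let $E_f$ be the corresponding central extension, with underlying set $Z\times X$. Let $D$ be the preimage of $\Phi(X)$ in $E_f$. Commutators and $p$-th powers in $E_f$ depend only on the images of their arguments in $X$. We denote them by $[x,y]_f$ and $(x^p)_f$ for $x,y\in X$.

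Fix a normalized cocycle $f_0$. Let $\beta:V\times V\to Z$ be a uniformly random normalized cocycle, and put $f(x,y)=f_0(x,y)+\beta(\bar x,\bar y)$. Products in which one factor lies in $D$ do not depend on $\beta$. In particular, $D$ is the same group for all $\beta$. Moreover,
\begin{equation}\label{eq twist}
[x,y]_f=[x,y]_{f_0}\,\omega(\bar x,\bar y),\qquad (x^p)_f=(x^p)_{f_0}\,\pi(\bar x),
\end{equation}
where $\omega$ and $\pi$ are the commutator and power maps of the extension of $V$ defined by $\beta$. The map $\omega$ is a uniformly random alternating bilinear map $V\times V\to Z$. When $p$ is odd, $\pi$ is a uniformly random linear map $V\to Z$.

Call a subspace $U$ of $V$ \textbf{large} if its codimension is at most $1+\log n$. There are $p^{O(\epsilon n^2)}$ large subspaces. For each of them we fix a basis $e_1,\ldots,e_u$, and we write $\iota:U\to V$ for the inclusion. Note that $r$, $u$ and $u-m$ are all of the form $(2/3+O(\epsilon))n$.

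\begin{lemman}\label{lem derived}
With probability at least $1-p^{-(2/9-O(\epsilon))n^2}$, we have $Z\leq R'$ for every $R\leq E_f$ whose image in $V$ is large.
\end{lemman}

\begin{proof}[\textbf{Proof.}]
Suppose that $R$ has large image $U$, and that $R'\cap Z$ lies in a hyperplane $Z_1$ of $Z$. Put $K=R'Z_1$, so that $K\leq D$ and $K\cap Z=Z_1$. There are $x_1,\ldots,x_u\in X$ with $\bar x_i=e_i$ and $[x_i,x_j]_f\in K$ for all $i,j$.

Given $U$, there are at most $p^{z+(m+1)^2+um}$ choices for $Z_1$, $K$ and the $x_i$. For a fixed choice, (\ref{eq twist}) prescribes all the values $\omega(e_i,e_j)$ modulo $Z_1$. This has probability at most $p^{-u(u-1)/2}$.
\end{proof}

A \textbf{pattern} consists of a large subspace $U$, elements $x_1,\ldots,x_u,y_1,\ldots,y_u$ of $X$ with $\bar x_i=e_i$, a subgroup $Y$ with $Z\leq Y\leq D$ such that $Y/Z$ contains all $[x_i,x_j]$ and $x_i^p$, and a homomorphism $\psi:Y\to D$. This notion does not involve $\beta$. We say that the pattern is \textbf{realized} if
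\begin{equation}\label{eq realized}
[x_i,x_j]_f\,\psi=[y_i,y_j]_f\quad\text{and}\quad (x_i^p)_f\,\psi=(y_i^p)_f\qquad\text{for all } i,j.
\end{equation}

For each elementary abelian group $W$ with $Z\leq W\leq D$, fix a retraction $W\to Z$. A pattern determines two linear maps. The first is $g:U\to V$, given by $e_ig=\bar y_i$. The second is $A:Z\to Z$, which is $\psi|_Z$ followed by the retraction of the elementary abelian group $W=\langle Z,Z\psi\rangle$. We call the pattern \textbf{proper} if $g$ has rank at least $u-m$ and $(g,A)\neq(\iota,1)$.

\begin{lemman}\label{lem patterns}
The expected number of realized proper patterns is at most $p^{-(1/9-O(\epsilon))n^2}$.
\end{lemman}

\begin{proof}[\textbf{Proof.}]
Fix $U$, $g$ and $A$. There are $p^{2um}$ choices for the $x_i$ and $y_i$, and at most $p^{2m^2}$ for $Y$ and $W$. The map $\psi|_Z$ is determined by $A$ and a linear map $Z\to W/Z$, and it has at most $p^{m(z+m)}$ extensions to $Y$. So at most $p^{3mn}$ patterns give rise to $(U,g,A)$.

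Substitute (\ref{eq twist}) into (\ref{eq realized}), collect the terms involving $\omega$ or $\pi$ on one side, and apply the retraction. We see that a given pattern can be realized only if
$$\Lambda_\omega(v,w)=\omega(v,w)A-\omega(vg,wg)\quad (v,w\in U)\qquad\text{and}\qquad \pi(e_i)A-\pi(e_ig)\quad (i\leq u)$$
take certain values that do not depend on $\beta$. If the linear map $\omega\mapsto\Lambda_\omega$ has rank at least $L$, then the pattern is realized with probability at most $p^{-L}$.

Let $k\leq3$ be maximal such that there are $v_1,\ldots,v_k\in U$ for which $v_1,\ldots,v_k,v_1g,\ldots,v_kg$ are linearly independent. Let $V_0$ be the span of these $2k$ vectors, and put $l=u-m-6$. As the pattern is proper, there are $w_1,\ldots,w_l\in U$ whose images under $g$ are independent modulo $V_0$. We can find $\omega$ having all $v_i$ in its radical and taking arbitrary values at the pairs $(v_ig,w_jg)$. For such $\omega$ we have $\Lambda_\omega(v_i,w_j)=-\omega(v_ig,w_jg)$. So we may take $L=zkl$.

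We now sum over $(g,A)$ in four cases. The choices of $U$ and the factor $p^{3mn}$ contribute only $p^{O(\epsilon n^2)}$.

\textit{Case 1: $k=3$.} There are at most $p^{r^2+z^2}$ pairs $(g,A)$, and $r^2+z^2-3zl=(-1/9+O(\epsilon))n^2$.

\textit{Case 2: $k=1$ or $k=2$.} Let $U_1$ be a complement to $U\cap V_0$ in $U$. By the maximality of $k$, we have $vg\in\langle v\rangle+V_0$ for every $v\in U_1$. So there is a scalar $a$ such that $g-a\iota$ maps $U_1$ into $V_0$, and $g-a\iota$ has rank at most $8$. Hence there are at most $p^{1+16r+z^2}$ pairs $(g,A)$, and $1+16r+z^2-zl=(-1/9+O(\epsilon))n^2$.

If $k=0$, then $g=a\iota$ for a scalar $a$, which is nonzero as $g\neq0$.

\textit{Case 3: $g=a\iota$ and $A\neq a^2$.} Here $\Lambda_\omega(v,w)=\omega(v,w)(A-a^2)$, so we may take $L=u(u-1)/2$. There are at most $p^{1+z^2}$ pairs, and $1+z^2-L=(-1/9+O(\epsilon))n^2$.

\textit{Case 4: $g=a\iota$ and $A=a^2$.} Then $a\neq1$, and so $p$ is odd. The values $(a^2-a)\pi(e_i)$ are prescribed, which has probability at most $p^{-zu}$. There are at most $p$ pairs, and $1-zu=(-2/9+O(\epsilon))n^2$.
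\end{proof}

\begin{lemman}\label{lem rigid}
Suppose that the conclusion of Lemma \ref{lem derived} holds and that no proper pattern is realized. Then $\Phi(E_f)=D$ and $E_f$ is rigid.
\end{lemman}

\begin{proof}[\textbf{Proof.}]
We have $Z\leq E_f'$, and so $\Phi(E_f)=D$. Let $R\leq E_f$ with $|E_f:RD|\leq pn$, so that the image $U$ of $R$ in $V$ is large. Let $\phi:R\to E_f$ be an injective homomorphism, and suppose that $\overline{x\phi}\neq\bar x$ for some $x\in R$.

The group $R$ is generated by the set of all preimages in $R$ of $e_1,\ldots,e_u$. So we can choose preimages $t_1,\ldots,t_u\in R$ such that the linear map $g:e_i\mapsto\overline{t_i\phi}$ differs from $\iota$. Put $R_0=\langle t_1,\ldots,t_u\rangle$ and $Y=\Phi(R_0)$. Then $Z\leq Y\leq D$ and $Y\phi=\Phi(R_0\phi)\leq D$. Therefore the images of the $t_i$ and the $t_i\phi$ in $X$, together with $\psi=\phi|_Y$, form a realized pattern. The rank of $g$ is
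$$\log|(R_0\phi)D:D|\geq\log|R_0|-\log|D|\geq(u+z)-(z+m)=u-m.$$
So the pattern is proper, which is a contradiction.
\end{proof}

It remains to pass from cohomology classes to isomorphism types.

\begin{proof}[\textbf{Proof of Theorem \ref{thm fibre}}]
Let $\A$ be the set of classes $[f]\in H^2(X,Z)$ such that $\Omega_1(Z(E_f)\cap D)=Z$. This condition involves only products with a factor in $D$. So $\A$ is a union of cosets of the image of the inflation $H^2(V,Z)\to H^2(X,Z)$. The random class considered above is uniformly distributed on the coset of $[f_0]$. Hence the bounds of Lemmas \ref{lem derived} and \ref{lem patterns} can be averaged over $\A$. Let $\tau=p^{-(1/9-O(\epsilon))n^2}$ be a common bound for the probability of failure in the first lemma and the expectation in the second.

Let $\A_1$ be the set of classes in $\A$ with $\Phi(E_f)=D$. For these classes, $Z=Z^{\circ}(E_f)$ is characteristic in $E_f$. Therefore the groups in the theorem correspond bijectively to the orbits of $G=Aut(X)\times Aut(Z)$ on $\A_1$. By Lemma \ref{lem rigid}, all but $2\tau|\A|$ classes in $\A$ lie in $\A_1$ and define rigid groups. In particular, there are at least $|\A|/(2|G|)$ orbits.

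The number of nonrigid orbits is $|G|^{-1}\sum_\xi|G_\xi|$, where $\xi$ runs over the nonrigid classes in $\A_1$. At most $p^{rm}$ elements $(\alpha,A)$ of $G$ have $A=1$ and $\alpha$ trivial on $V$. Let $(\alpha,A)$ be any other element of the stabilizer of $\xi=[f]$. It is induced by an automorphism $\phi$ of $E_f$. Take $U=V$, fix the $x_i$ once and for all, and put $y_i=x_i\alpha$, $Y=D$ and $\psi=\phi|_D$. This is a realized proper pattern, and it determines $(\alpha,A)$. Thus
$$\sum_\xi|G_\xi|\leq 2\tau|\A|p^{rm}+\tau|\A|.$$
So the proportion of nonrigid orbits is at most $6\tau p^{rm}$. As $rm\leq\epsilon n^2$, the result follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm B} and Corollary \ref{cor C}}

\begin{proof}[\textbf{Proof of Theorem B}]
Fix $\epsilon$ so small that the bound in Theorem \ref{thm fibre} is at most $p^{-2n^2/19}$. Sorting the $\epsilon$-typical groups $P$ according to $P/Z^{\circ}(P)$, we see that the proportion of nonrigid groups among them is at most $p^{-2n^2/19}$. By Theorem \ref{thm typical} and Lemma \ref{lem quoted}(a), the proportion of groups which are not $\epsilon$-typical is at most $p^{-\eta n^3+4n^2/9}$. The sum of the two bounds is at most $p^{-n^2/10}$ once $n$ exceeds an absolute constant.
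\end{proof}

\begin{proof}[\textbf{Proof of Corollary C}]
By Theorem \ref{thm B}, it is enough to consider a rigid group $P$. Parts (a) and (b) follow from Theorem \ref{thm A}, and (c) follows from (b) by the Frobenius $p$-nilpotency theorem. The fusion system of a block is saturated, so the blocks in (d) are nilpotent by (b), and the Morita equivalence is Puig's theorem \cite{Pui}. Part (e) follows from Lemma \ref{lem series}(b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aov} K. K. S. Andersen, B. Oliver and J. Ventura, Reduced fusion systems over $2$-groups of small order, arXiv:1606.05059.

\bibitem{Ako} M. Aschbacher, R. Kessar and B. Oliver, \textit{Fusion Systems in Algebra and Topology}, Cambridge University Press, 2011.

\bibitem{Bnv} S. R. Blackburn, P. M. Neumann and G. Venkataraman, \textit{Enumeration of Finite Groups}, Cambridge University Press, 2007.

\bibitem{Blo} C. Broto, R. Levi and B. Oliver, The homotopy theory of fusion systems, \textit{J. Amer. Math. Soc.} \textbf{16} (2003), 779--856.

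\bibitem{Dgps} A. D\'iaz, A. Glesser, S. Park and R. Stancu, Tate's and Yoshida's theorems on control of transfer for fusion systems, \textit{J. London Math. Soc.} \textbf{84} (2011).

\bibitem{Drv} A. D\'iaz, A. Ruiz and A. Viruel, All $p$-local finite groups of rank two for odd prime $p$, \textit{Trans. Amer. Math. Soc.} \textbf{359} (2007).

\bibitem{Ten} \textit{Fusion systems on groups of order $2^{10}$}, preprint, arXiv:2612.12978.

\bibitem{Gre} J. A. Green, On the number of automorphisms of a finite group, \textit{Proc. Roy. Soc. London Ser. A} \textbf{237} (1956).

\bibitem{HM} G. T. Helleloid and U. Martin, The automorphism group of a finite $p$-group is almost always a $p$-group, \textit{J. Algebra} \textbf{312} (2007).

\bibitem{HP} H.-W. Henn and S. Priddy, $p$-nilpotence, classifying space indecomposability, and other properties of almost all finite groups, \textit{Comment. Math. Helv.} \textbf{69} (1994).

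\bibitem{Hig} G. Higman, Enumerating $p$-groups. I: Inequalities, \textit{Proc. London Math. Soc.} \textbf{10} (1960).

\bibitem{Hup} B. Huppert, \textit{Endliche Gruppen I}, Springer, 1967.

\bibitem{Kiz} M. Y. K{\i}zmaz, A generalization of Alperin fusion theorem and its applications, arXiv:2204.11303.

\bibitem{Man} A. Mann, Some questions about $p$-groups, \textit{J. Austral. Math. Soc. Ser. A} \textbf{67} (1999).

\bibitem{Mar} U. Martin, Almost all $p$-groups have automorphism group a $p$-group, \textit{Bull. Amer. Math. Soc.} \textbf{15} (1986).

\bibitem{MP} J. Martino and S. Priddy, On the cohomology and homotopy of Swan groups, \textit{Math. Z.} \textbf{225} (1997).

\bibitem{PS} C. Parker and J. Semeraro, Algorithms for fusion systems with applications to $p$-groups of small order, arXiv:2003.01600.

\bibitem{Pui} L. Puig, Nilpotent blocks and their source algebras, \textit{Invent. Math.} \textbf{93} (1988).

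\bibitem{Sim} C. C. Sims, Enumerating $p$-groups, \textit{Proc. London Math. Soc.} \textbf{15} (1965).

\bibitem{Stan} R. Stancu, Control of fusion in fusion systems, \textit{J. Algebra Appl.} \textbf{5} (2006).

\bibitem{Tat} J. Tate, Nilpotent quotient groups, \textit{Topology} \textbf{3} (1964), suppl. 1.

\bibitem{Thv} J. Th\'evenaz, Most finite groups are $p$-nilpotent, \textit{Exposition. Math.} \textbf{11} (1993).

\bibitem{Yos} T. Yoshida, Character-theoretic transfer, \textit{J. Algebra} \textbf{52} (1978).

\end{thebibliography}

\end{document}
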